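\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amssymb}
\title{The homeomorphism groups of 3-manifolds and their PL and Lipschitz subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\UU}{\mathcal U}
\newcommand{\NN}{\mathcal N}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Int}{\operatorname{Int}}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
We prove that the homeomorphism group of a compact 3-manifold is an ANR, and hence a Hilbert manifold. This settles the Homeomorphism Group Problem in dimension three. For a noncompact connected PL 3-manifold $M$ we show that the triple $(\HH(M)_0,\HH^{\rm PL}(M)_0,\HH^{\rm PL,c}(M)_0)$ is a $(s^\infty,\sigma^\infty,\sigma^\infty_f)$-manifold exactly when $\HH(M)_0$ is locally contractible. This condition holds for interiors of compact manifolds, but not for every $M$. Lipschitz subgroups are treated as well, and all results hold relative to a compact subpolyhedron.
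\end{abstract}

\maketitle

\section{Introduction}

This article extends to dimension three the results of T.~Yagasaki \cite{Ya3} on groups of PL and Lipschitz homeomorphisms of surfaces. We keep his notation. Thus $\HH_X(M)$ is the group of those homeomorphisms of $M$ which fix $X$ pointwise, with the compact-open topology, and $\HH_\partial(M)=\HH_{\partial M}(M)$. The superscripts PL, LIP, loc\,LIP and c select the PL, Lipschitz, locally Lipschitz and compactly supported elements. The subscript 0 selects the connected component of the identity. Manifolds may have boundary.

For a compact surface the homeomorphism group is an ANR, by Mason \cite{Ma} and Luke and Mason \cite{LM}. Its PL subgroup was studied by Geoghegan and Haver \cite{GH}. The main theorem of \cite{Ya3}, which builds on \cite{Ya1, Ya2}, says that
\[ (\HH_X(M)_0,\ \HH_X^{\rm PL}(M)_0,\ \HH_X^{\rm PL,c}(M)_0) \tag{1} \]
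is a $(s^\infty,\sigma^\infty,\sigma_f^\infty)$-manifold for every noncompact connected PL 2-manifold $M$ and every compact subpolyhedron $X$.

In higher dimensions the first obstacle is the ANR property. Whether $\HH(M)$ is an ANR, or equivalently a Hilbert manifold, for a compact $n$-manifold $M$ is the \emph{Homeomorphism Group Problem} \cite{We}, \cite[\S1]{BMSY}. The answer is affirmative for Hilbert cube manifolds (Ferry \cite{Fe}, Toru\'nczyk), but to our knowledge it has been open for every finite $n\geq3$. Hamstrom \cite{Hs} proved local connectedness in all degrees for $n=3$, and \v Cernavski\u\i\ \cite{Ch} and Edwards and Kirby \cite{EK} proved local contractibility for all $n$. These properties do not imply the ANR property, even for topological groups \cite{Ca}. We solve the problem for $n=3$.

\begin{theorem}
Suppose $M$ is a compact connected PL 3-manifold and $X\neq M$ is a subpolyhedron. Then $\HH_X(M)$ is an ANR and a $s$-manifold. If $M$ is a Euclidean PL manifold, then $(\HH_X(M)_0,\HH^{\rm LIP}_X(M)_0,\HH^{\rm PL}_X(M)_0)$ is a $(s,\Sigma,\sigma)$-manifold.
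\end{theorem}

Every 3-manifold can be triangulated, so the first assertion covers all compact topological 3-manifolds. In the noncompact case we determine exactly when the theorems of \cite{Ya3} remain true.

\begin{theorem}
Suppose $M$ is a noncompact connected PL 3-manifold and $X$ is a compact subpolyhedron. The following are equivalent:

{\rm (a)} $\HH_X(M)_0$ is locally contractible.

{\rm (b)} $\HH_X(M)_0$ is an ANR.

{\rm (c)} The triple {\rm (1)} is a $(s^\infty,\sigma^\infty,\sigma_f^\infty)$-manifold.

\noindent If these conditions hold and $M$ is Euclidean, then
\[ (\HH_X(M)_0,\ \HH_X^{\rm loc\,LIP}(M)_0,\ \HH_X^{\rm LIP}(M)_0,\ \HH_X^{\rm PL,c}(M)_0) \tag{2} \]
is a $(s^\infty,\Sigma^\infty,\Sigma^\infty_f,\sigma_f^\infty)$-manifold, and the same is true with $\HH_X^{\rm LIP,c}(M)_0$ in the third place.
\end{theorem}

For surfaces condition (a) is automatic. For 3-manifolds it is not.

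\begin{theorem}
{\rm (i)} Suppose $M$ contains a compact submanifold $N$ such that $\cl(M\setminus N)$ is a collar $\Fr N\times[0,\infty)$ on $\Fr N$. Then the conditions of Theorem 1.2 hold for every $X$.

{\rm (ii)} They fail when $M=\R^3\setminus\{(i,0,0):i\in\mathbb N\}$ and $X=\emptyset$.
\end{theorem}

Known weak homotopy types now determine topological types. For example, Hatcher's theorem \cite{Ha2} gives the following.

\begin{corollary}
We have $\HH_\partial(B^3)\cong\ell_2$, $\HH(\mathbb S^3)\cong O(4)\times\ell_2$ and $\HH(\R^3)\cong O(3)\times\ell_2$. For $(M,X)=(\R^3,\emptyset)$ the triple {\rm (1)} is homeomorphic to $(s^\infty,\sigma^\infty,\sigma_f^\infty)\times SO(3)$.
\end{corollary}

To prove Theorem 1.1 we approximate the identity map of $\HH_X(M)$ by maps which factor through ANR's. We proceed one handle at a time, as in \cite{EK, KS}. A construction by induction over the skeleta of a nerve ordinarily loses some control in each dimension, and the dimension of the nerve is unbounded. We avoid this loss by using the theorem of Waldhausen, Hatcher and Ivanov. It shows that the relevant space of disks or annuli in an \emph{arbitrary finite intersection} of product regions is weakly contractible (Lemma 4.1). The use of homotopically trivial intersections is classical in ANR theory and underlies Mason's work \cite{Ma}. Incompressible surfaces in open subsets of $\R^3$ were applied to a different problem on $C^0$-small homeomorphisms by Pardon \cite{Pa}. We do not settle the problem for $n\geq4$.

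Section 2 reduces Theorems 1.1 and 1.2 to the ANR property and the homotopy absorption property, and gives a criterion for the former. Section 3 collects the results from geometric topology that we use. Section 4 proves the ANR property in the compact case. Section 5 treats homotopy absorption and noncompact manifolds, and Section 6 lists open problems. We write $I=[0,1]$, and all maps are continuous.

\section{Infinite-dimensional manifolds and ANR's}

\subsection{Basic facts on infinite-dimensional manifolds}\mbox{}

Let $s=\R^\infty\cong\ell_2$. Let $\Sigma$ and $\sigma$ be its subspaces of bounded and of finitely supported sequences. The subspaces $\Sigma^\infty_f\subset\Sigma^\infty$ and $\sigma^\infty_f\subset\sigma^\infty$ of $s^\infty$ consist of the points with finitely many nonzero coordinates. A tuple is a manifold modeled on a given tuple if it is locally homeomorphic to that tuple. A Euclidean PL manifold is a PL manifold embedded as a closed subpolyhedron of some $\R^N$, with the induced metric. Every PL manifold has such an embedding.

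A subset $A\subset Y$ has the \emph{homotopy negligible (h.n.) complement} if some homotopy $\alpha_t:Y\to Y$ satisfies $\alpha_0=id$ and $\alpha_t(Y)\subset A$ for $t>0$. It suffices to find such a homotopy, with values in $Y$, on a neighborhood of each point \cite[Fact 4.1(i)]{Ya1}.

The characterization theorems and the class and stability properties in \cite{Ya3} are proved there in all dimensions. Together they give the next statement \cite[Theorem 2.1, Propositions 2.1, 4.1, 5.2, 5.3, Lemma 4.1]{Ya3}.

\begin{proposition}
Suppose $M$ is a connected Euclidean PL manifold of positive dimension and $X\ne M$ is a compact subpolyhedron. Assume that $\HH_X(M)_0$ is an ANR in which $\HH_X^{\rm PL,c}(M)_0$ has the h.n.\ complement.

{\rm (i)} If $M$ is compact, then the triple in Theorem 1.1 is a $(s,\Sigma,\sigma)$-manifold.

{\rm (ii)} If $M$ is noncompact, then {\rm (1)} is a $(s^\infty,\sigma^\infty,\sigma_f^\infty)$-manifold, and both quadruples in Theorem 1.2 are $(s^\infty,\Sigma^\infty,\Sigma^\infty_f,\sigma_f^\infty)$-manifolds.

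{\rm (iii)} If $\HH_X(M)_0$ is homotopy equivalent to a compact polyhedron $P$, then each of these tuples is homeomorphic to the product of its model with $P$.
\end{proposition}

Suppose that $\HH_X(M)_0$ is an ANR in which $\HH^{\rm PL,c}_X(M)\cap\HH_X(M)_0$ has the h.n.\ complement. Then for every subgroup $H$ between $\HH^{\rm PL,c}_X(M)$ and $\HH_X(M)$ the intersection $H\cap\HH_X(M)_0$ is path connected, and so equals $H_0$. We may therefore work with these intersections.

\subsection{Proof of Theorems 1.1 and 1.2}\mbox{}

For compact $M$ the hypotheses of Proposition 2.1 are verified in Propositions 4.1 and 5.1. Since $\HH_X(M)$ is then a topological sum of copies of $\HH_X(M)_0$, Theorem 1.1 follows. For noncompact $M$, Proposition 5.2 derives the same hypotheses from condition (a). The implications (c) $\Rightarrow$ (b) $\Rightarrow$ (a) are immediate, so Theorem 1.2 follows.

For Corollary 1.1, recall that $\HH_\partial(B^3)$ is contractible by the Alexander trick, and that $O(4)\to\HH(\mathbb S^3)$ and $O(3)\to\HH(\R^3)$ are weak homotopy equivalences \cite[Appendix]{Ha2}. By Theorems 1.1--1.3 these are homotopy equivalences of ANR's, and Proposition 2.1(iii) applies.

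\subsection{Maps which factor through ANR's}\mbox{}

Call a map \emph{admissible} if it factors through a metrizable ANR. Admissibility is preserved by composition with any map on either side, and by pointwise products in a topological group. We say that a space has \emph{CW type} if it is homotopy equivalent to a CW complex. This is equivalent to its identity map being homotopic to an admissible map, and any space dominated by a space of CW type has CW type \cite{Mi}.

If a neighborhood of $1$ in a topological group $G$ contracts in $G$, then the contraction can be normalized by translation so as to fix $1$. Hence $G$ is locally contractible. The next lemma is a variant for groups of Hanner's domination criterion \cite{Hn}.

\begin{lemma}
Let $G$ be a locally contractible group with a compatible left invariant metric $\rho$, and let $\UU$ be an open neighborhood of $1$. If the inclusion $\UU\subset G$ is a uniform limit of admissible maps, then $G$ is an ANR.
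\end{lemma}

\begin{proof}
For $g$ near $1$ choose $c(g,t)\in G$ continuously, with $c(g,0)=c(1,t)=1$ and $c(g,1)=g$. Let $B$ be closed in a metric space $Y$, and let $f:B\to\UU$ be a map. By hypothesis there are open sets $O_n\supset B$ and maps $F_n:O_n\to G$ with $\rho(F_n,f)<2^{-n}$ on $B$. After shrinking the $O_n$ we have $\cl O_{n+1}\subset O_n$, $\bigcap_nO_n=B$, and $\rho(F_n,F_{n+1})<2^{1-n}$ on $O_{n+1}$.

Take $\beta_n:Y\to I$ supported in $O_{n+1}$ and equal to $1$ on $O_{n+2}$. Put $F=f$ on $B$, and for all large $n$ put
\[ F=F_n\cdot c(F_n^{-1}F_{n+1},\beta_n)\quad\text{on }O_{n+1}\setminus O_{n+2}. \]
These formulas fit together continuously off $B$. The supremum of $\rho(F,F_m)$ over $O_{m+1}$ tends to $0$ as $m\to\infty$, so $F$ is continuous at the points of $B$ too. Restricting to $F^{-1}(\UU)$, we see that $\UU$ is an ANR. Since the ANR property is local \cite{Hn}, $G$ is an ANR.
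\end{proof}

We use three standard facts. A bundle with contractible fiber over a paracompact base has a section, and a numerable principal bundle with contractible total space is universal \cite{Do}. The total space of a Hurewicz fibration has CW type if the base and the fibers do \cite{Sc}.

\begin{lemma}
{\rm (i)} Let $p:Z\to K$ be a bundle over an ANR, with fiber of CW type. Then $Z$ has CW type, and there is an admissible map $a:Z\to Z$ with $pa=p$.

{\rm (ii)} A topological group $\Omega$ of CW type has a universal principal bundle whose base is a CW complex.
\end{lemma}

\begin{proof}
(i) The map $p$ is a Hurewicz fibration, so $Z$ has CW type. Choose an ANR $K'$, maps $u:Z\to K'$ and $v:K'\to Z$, and a homotopy from $vu$ to $id_Z$. The track of $z$ projects to a path $\omega_z$ from $pvu(z)$ to $p(z)$. The space
\[ K''=\{(q,\omega):q\in K',\ \omega:I\to K,\ \omega(0)=pv(q)\} \]
is an ANR by the homotopy extension theorem. Lifting paths gives $v':K''\to Z$ with $pv'(q,\omega)=\omega(1)$. Put $a(z)=v'(u(z),\omega_z)$.

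(ii) Pull Milnor's universal bundle back to a CW approximation of its base. The new total space is weakly contractible and has CW type, so it is contractible.
\end{proof}

\section{Deformation of homeomorphisms}

The first result is the deformation theorem of Edwards and Kirby \cite{EK}, in the form for subpolyhedra due to Siebenmann \cite{Si}.

\begin{proposition}
Let $X$ be a closed subpolyhedron of a PL manifold $M$.

{\rm (i)} Let $C\subset U\subset M$, with $C$ compact and $U$ open. Consider the open embeddings $u:U\to M$ which fix $U\cap X$ pointwise and are sufficiently near the inclusion. To each of them one can assign continuously an element $\widehat u\in\HH_X(M)$, supported in a fixed compact subset of $U$, with $\widehat u=u$ on $C$. The inclusion is assigned $id_M$.

{\rm (ii)} If $\cl(M\setminus X)$ is compact, then $\HH_X(M)$ is locally contractible.
\end{proposition}

We need the resulting isotopy extension theorem over an arbitrary metrizable parameter space.

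\begin{lemma}
Let $Y$ be metrizable, and let $\phi:Y\times I\to\HH_X(M)$ be a map with $\phi_{y,0}=id$. Let $C_y$ $(y\in Y)$ be an upper semicontinuous family of compact subsets of $M$. Let $O$ be an open set containing every $\phi_{y,t}(C_y)$. Then there is a map $g:Y\times I\to\HH_X(M)$ such that $g_{y,0}=id$ and $g_{y,t}=\phi_{y,t}$ on $C_y$. Locally in $y$, all the $g_{y,t}$ are supported in one compact subset of $O$.
\end{lemma}

\begin{proof}
Given $y_0$, take a compact neighborhood $C$ of $C_{y_0}$ with $\phi_{y_0,t}(C)\subset O$ for all $t$. For $(y,t)$ near $(y_0,t_0)$, apply Proposition 3.1(i) to $u_{y,t}=\phi_{y,t}\phi_{y_0,t_0}^{-1}|_O$ and the compact set $\phi_{y_0,t_0}(C)$. Then $\widehat u_{y,t}\widehat u_{y,t'}^{\,-1}$ sends $\phi_{y,t'}(x)$ to $\phi_{y,t}(x)$ for $x\in C$. Composing such maps along a fine subdivision of $I$ solves the problem near $y_0$.

Now take local solutions $g^j$ over a locally finite open cover indexed by an ordered set, and a subordinate partition of unity $(\beta_j)$. Put $b_j=\sum_{i\leq j}\beta_i(y)$ and $b_j'=b_j-\beta_j(y)$. Define
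\[ g_{y,t}=\prod_j g^j_{y,tb_j}\,\bigl(g^j_{y,tb'_j}\bigr)^{-1}, \]
with later factors on the left. For $x\in C_y$ the $j$-th factor sends $\phi_{y,tb_j'}(x)$ to $\phi_{y,tb_j}(x)$. Hence the product sends $x$ to $\phi_{y,t}(x)$.
\end{proof}

The essential three-dimensional input is the following.

\begin{proposition}
Let $Q\subset\R^3$ be a compact connected PL 3-submanifold with connected complement, and let $q\in\partial Q$. Then $\pi_j(\HH_\partial(Q))=0$ for $j\geq1$, and $\pi_0(\HH_\partial(Q))\to\operatorname{Aut}\pi_1(Q,q)$ is injective.
\end{proposition}

Indeed, $Q$ is irreducible and aspherical and $\partial Q$ is connected. By obstruction theory the assertions hold for the space of self homotopy equivalences of $Q$ fixing $\partial Q$. This space is weakly equivalent to the simplicial group of PL homeomorphisms fixing $\partial Q$, by Waldhausen \cite{Wa} and Hatcher \cite{Ha1}; see also Ivanov \cite{Iv} and \cite[Theorem 2]{Ha3}. In dimension three the PL, smooth and topological groups are weakly equivalent \cite[Essay V]{KS}, \cite{Ce}, \cite{Ha2}.

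\section{ANR property of homeomorphism groups of compact 3-manifolds}

\begin{proposition}
If $M$ is a compact PL 3-manifold and $X$ is a subpolyhedron, then $\HH_X(M)$ is an ANR.
\end{proposition}

Until the last paragraph of this section we work in a slightly different setting: $M$ is a PL 3-manifold without boundary, and $X$ is a closed subpolyhedron with $\cl(M\setminus X)$ compact.

\subsection{Handles}\mbox{}

Let $|\cdot|$ be the maximum norm. A \emph{$k$-chart} for $(M,X)$ is an open subset of $M$, with PL coordinates $(x,z)\in\R^k\times\R^{3-k}$, in which $X$ is given by
\[ \{|x|\geq1\}\cup(\R^k\times J). \]
Here $J\subset\R^{3-k}$ is either empty or a closed polyhedral cone with vertex $0$, and $J=\emptyset$ if $k=3$. Put $V_b=\{|x|\leq1,\ |z|\leq b\}$. We say that $X'=X\cup V_1$ is obtained by adding a handle of index $k$. A \emph{decomposition} of $(M,X)$ is a sequence $X=X_0\subset\dots\subset X_m=M$ of such additions, with nondecreasing indices. The same definitions make sense in dimensions less than three.

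Decompositions come from triangulations in the usual way \cite[Chapter 6]{RS}. Triangulate $M$ with $X$ as a subcomplex. For the simplices $\Delta$ of $\cl(M\setminus X)$, in order of increasing dimension, add the star of the barycenter of $\Delta$ in the second derived subdivision. This star is the product of its intersections with $\Delta$ and with the dual cell. It meets $X$ in the product of the first factor with a subcone of the second, and this subcone is empty if $\Delta\not\subset X$. A thin collar around the star gives the chart. Thus for every $\varepsilon>0$ there is a decomposition in which all charts have diameter less than $\varepsilon$ and the charts of any one index are disjoint.

Given a $k$-chart, write
\[ \Gamma=\HH_X(M),\qquad\Gamma'=\HH_{X'}(M),\qquad\Gamma(A)=\{h\in\Gamma:h=id\text{ outside }A\}. \]
Since $\R^k\times J$ is a cone or empty, the Alexander isotopy $p\mapsto t\,h(p/t)$ contracts $\Gamma(V_b)$.

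\begin{proposition}
Suppose $\Gamma'$ has CW type. Then $\Gamma$ has CW type. Moreover, there are maps $a:\Gamma\to\Gamma$, $r:\Gamma\to\Gamma'$ and $g:\Gamma\to\Gamma(V_8)$, with $a$ admissible, such that
\[ h=a(h)\,r(h)\,g(h)\qquad(h\in\Gamma). \]
\end{proposition}

We prove this for all $(M,X)$ by downward induction on $k$. For $k=3$ we have $\Gamma=\Gamma'\times\Gamma(V_8)$, and we take $a(h)=id$.

Let $k\leq2$. By the inductive hypothesis, applied repeatedly, the homeomorphism group of any pair has CW type if the pair has a decomposition with all indices greater than $k$. This applies to
\[ \Omega=\Gamma(V_8)\cap\Gamma'. \]
To see this, put $\mathbb S^{2-k}=\{|z|=1\}$ and $L=J\cap\mathbb S^{2-k}$. Then $\Omega$ is isomorphic to the group of homeomorphisms of $\R^{k+1}\times\mathbb S^{2-k}$ which fix
\[ (\{|x'|\geq1\}\times\mathbb S^{2-k})\cup(\R^{k+1}\times L) \]
pointwise. Multiplying the charts of a decomposition of $(\mathbb S^{2-k},L)$ by $\R^{k+1}$ gives a decomposition of this pair with all indices greater than $k$. Hence $\Omega$ has CW type.

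The inductive step occupies the next three subsections.

\subsection{Handles whose core is fixed}\mbox{}

Assume $J\neq\emptyset$. Put $O=\{|z|<8\}$, so that $\Gamma(O)\subset\Gamma(V_8)$.

We first squeeze $V_1$ towards $X$. For $|x|\leq1$ and $\theta\in\mathbb S^{2-k}$ let $w(x,\theta)=\min\{1-|x|,\operatorname{dist}(\theta,L)\}$, omitting the second term if $L=\emptyset$. For $0<\tau\leq1$ define $\mu_\tau\in\Gamma(V_8)$ as follows. It preserves each segment $\{(x,\lambda\theta):0\leq\lambda\leq8\}$, is linear on $0\leq\lambda\leq1$ and on $1\leq\lambda\leq8$, and sends $\lambda=1$ to
\[ \lambda=\frac{\tau}{\tau+(1-\tau)\,w(x,\theta)}. \]
Then $\mu_1=id$, and as $\tau\to0$ the compact sets $\mu_\tau(V_1)$ decrease to $X\cap V_1$. Every element of $\Gamma$ fixes $X\cap V_1$. By compactness and a partition of unity we obtain:

\smallskip
$(\ast)$ For each map $\phi:Y\times I\to\Gamma$ with $Y$ metrizable, there is a map $\tau:Y\to(0,1]$ such that $\phi_{y,t}\mu_{\tau(y)}(V_1)\subset O$ for all $y$ and $t$. Any smaller positive function has the same property.
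\smallskip

(1) \emph{$\Gamma$ has CW type.} Since $\Gamma$ is locally contractible, it suffices to treat $\Gamma_0$. Choose $\tau:\Gamma_0\to(0,1]$ with $h\mu_{\tau(h)}(V_1)\subset O$, and put
\[ Z=\{(h,g)\in\Gamma_0\times\Gamma(V_8):g=h\mu_{\tau(h)}\text{ on }V_1\}. \]
The projection $Z\to\Gamma_0$ has local sections. Indeed, near any point of $\Gamma_0$ we can choose paths $\phi_{h,t}$ from $id$ to $h$, depending continuously on $h$. Take $\tau'\leq\tau$ as in $(\ast)$ for these paths. The resulting path from $id=\mu_1$ through $\mu_{\tau'(h)}$ and $h\mu_{\tau'(h)}$ to $h\mu_{\tau(h)}$ keeps $V_1$ inside $O$, and Lemma 3.1 gives the section. Thus $Z\to\Gamma_0$ is a principal $\Omega$-bundle, with $\Omega$ acting on $g$ from the right.

By Lemma 2.2(ii) there are a principal $\Omega$-bundle $E$ over a CW complex and an equivariant map $e:Z\to E$. Since $\Gamma(V_8)$ is contractible, there is also an equivariant map $\gamma:E\to\Gamma(V_8)$. The associated bundle $E\times_\Omega\Gamma'$ has CW type. Consider the maps
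\begin{alignat*}{2}
\Gamma_0&\to E\times_\Omega\Gamma',&\qquad h&\mapsto[\,e(h,g),\ g^{-1}h\mu_{\tau(h)}\,],\\
E\times_\Omega\Gamma'&\to\Gamma,&\qquad[\xi,r]&\mapsto\gamma(\xi)\,r.
\end{alignat*}
In the first formula $(h,g)$ is any point of $Z$ over $h$, and the value does not depend on this choice. The composite has the form $h\mapsto c(h)\,h\,\mu_{\tau(h)}$ for a map $c:\Gamma_0\to\Gamma(V_8)$. It is therefore homotopic to the inclusion. So $\Gamma_0$ is dominated by a union of components of $E\times_\Omega\Gamma'$, and has CW type.

(2) \emph{The factorization.} By (1) there is a homotopy $\psi_t:\Gamma\to\Gamma$ with $\psi_0=id$ and $\psi_1$ admissible. Apply $(\ast)$ to $\phi_{h,t}=h^{-1}\psi_t(h)$ to get a new function $\tau$. Lemma 3.1, with $C_h=\mu_{\tau(h)}(V_1)$, gives $g_1:\Gamma\to\Gamma(V_8)$ such that $hg_1(h)=\psi_1(h)$ on $C_h$. Put
\[ a(h)=\psi_1(h)\mu_{\tau(h)},\qquad g(h)=\bigl(g_1(h)\mu_{\tau(h)}\bigr)^{-1},\qquad r(h)=a(h)^{-1}h\,g(h)^{-1}. \]
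Then $a$ is admissible, and $r(h)$ is the identity on $V_1$.

\subsection{Free handles of index 0}\mbox{}

Assume $k=0$ and $J=\emptyset$. The same chart is a $0$-chart for $X^*=X\cup\{0\}$, with cone $\{0\}$. By \S4.2 the conclusions of Proposition 4.2 hold for $\Gamma^*=\HH_{X^*}(M)$. The evaluation $h\mapsto h(0)$ makes $\Gamma$ a principal $\Gamma^*$-bundle over an open subset of $M$. By Lemma 2.2(i), $\Gamma$ has CW type, and there is an admissible map $a_0:\Gamma\to\Gamma$ with $a_0(h)^{-1}h\in\Gamma^*$. Factoring this element of $\Gamma^*$ completes this case.

\subsection{Free handles of index 1 and 2}\mbox{}

Assume $J=\emptyset$ and $k\in\{1,2\}$. For $0<b\leq4$ define
\[ T_b=\begin{cases}\{|x|\leq1,\ |z|\leq b\}&(k=2),\\ \{|x|\leq1,\ 2^{-b-1}\leq|z|\leq2^{b-1}\}&(k=1).\end{cases} \]
Let $O_b$ be the open subset of the chart obtained by dropping the condition on $x$ and making the inequalities on $z$ strict. Thus $O_b\subset T_b\cup X$ and $H_2(O_b)=0$. We identify $T_b$ with $S\times[-b,b]$, where $S$ is a disk for $k=2$ and an annulus for $k=1$. Then $T_b\cap X=\partial S\times[-b,b]$ and $T_4\subset V_8$.

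For an open set $W\subset M$, let $\mathbf G(W)$ be the simplicial group of those singular simplices of $\Gamma$ whose values are all supported in one compact subset of $W$. Let $\mathbf G(W)_0$ be its identity component. It acts by composition on the singular complex of the mapping space $\mathcal C(T_2,M)$.

\begin{lemma}
Let $W_1,\dots,W_l$ be open sets with $T_2\subset W_i\subset O_4$ and $H_2(W_i)=0$, and let $W=\bigcap_iW_i$. Then the orbit of the inclusion $T_2\subset M$ under $\mathbf G(W)_0$ is a contractible Kan complex.
\end{lemma}

\begin{proof}
We work in the chart $\R^3$. Let $P$ be the component of $W\cap\{|x|\leq1\}$ which contains $T_2$. The orbit is unchanged if we use only homeomorphisms supported in $P$.

Every compact subset of $P$ lies in a compact connected PL 3-submanifold $Q\subset P$ which is a neighborhood of $T_2$ in $P$. Let $D$ be a bounded component of $\R^3\setminus Q$. Clearly $D\subset\{|x|\leq1\}$. The 2-cycle $\Fr D$ is null-homologous in $W_i$, so it has winding number zero about every point outside $W_i$. Hence $D\subset W_i$ for all $i$, and $D\subset P$. Adding all such $D$ to $Q$, we may assume that $\R^3\setminus Q$ is connected.

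Put $Q_+=Q\cap(S\times[2,4])$ and $Q_-=Q\cap(S\times[-4,-2])$. The formula $(p,t)\mapsto(p,\max\{t,2\})$ retracts $Q$ onto $Q_+$, and there is a similar retraction onto $Q_-$. So $Q_\pm$ is connected, and $\pi_1(Q_\pm)\to\pi_1(Q)$ is injective. The complement of $Q_\pm$ is connected too, because $Q\setminus Q_\pm$ is connected and meets $\partial Q$. Thus Proposition 3.2 applies to $Q$, $Q_+$ and $Q_-$.

The stabilizer of the inclusion of $T_2$ in $\HH_\partial(Q)$ is $\HH_\partial(Q_+)\times\HH_\partial(Q_-)$. Both groups have trivial $\pi_j$ for $j\geq1$. Suppose an element of the stabilizer is isotopic to the identity in $\HH_\partial(Q)$. Choose base points in $\partial S\times\{\pm2\}\subset\partial Q$. The element acts trivially on $\pi_1(Q)$, hence on $\pi_1(Q_\pm)$, and so it lies in the identity component of the stabilizer. Therefore the inclusion of the stabilizer is injective on $\pi_0$.

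These properties pass to the directed unions over $Q$ of the singular complexes. The orbit is the base component of the quotient of the larger union by the smaller one. The quotient of a simplicial group by a subgroup is a Kan complex, and the exact homotopy sequence shows that this component is contractible.
\end{proof}

\begin{lemma}
There are a locally finite polyhedron $K$ and maps $\kappa:\Gamma\to K$ and $e:K\to\mathcal C(T_2,M)$ with the following properties.

{\rm (i)} Each $e(p)$ is the restriction of an element of $\Gamma$.

{\rm (ii)} For each $h\in\Gamma$ there is $g\in\Gamma(T_4)$ with $hg|_{T_2}=e(\kappa(h))$.
\end{lemma}

\begin{proof}
The set
\[ \NN=\{u\in\Gamma:u(T_2)\subset O_3,\ u^{-1}(T_3)\subset O_4\} \]
is an open neighborhood of $id$. Choose open neighborhoods $\NN_1,\NN_2$ of $id$ such that $\NN_1\NN_2\subset\NN$ and each element of $\NN_1^{-1}\NN_1$ is joined to $id$ by a path in $\NN_2$. Since $\Gamma$ is separable and metrizable, it has a star-finite open cover $\{\UU_i\}$ with $\UU_i\subset h_i\NN_1$ for some $h_i\in\Gamma$. Let $K$ be the nerve of this cover, and let $\kappa$ be given by a subordinate partition of unity. For a simplex $\alpha$ of $K$ put
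\[ \UU_\alpha=\bigcap_{i\in\alpha}\UU_i,\qquad W_\alpha=\bigcap_{i\in\alpha}h_i(O_3). \]
For $h\in\UU_\alpha$ and $i\in\alpha$ we have $h_i^{-1}h\in\NN$, and so
\[ T_2\subset h^{-1}h_i(O_3)\subset O_4. \tag{3} \]
Let $\mathbf E_\alpha$ be the orbit of $h|_{T_2}$ under $\mathbf G(W_\alpha)_0$. By (3) and Lemma 4.1 it is a contractible Kan complex.

This orbit does not depend on the choice of $h\in\UU_\alpha$. Indeed, for $h'\in\UU_\alpha$ join $id$ to $h^{-1}h'$ by a path $u_t$ in $\NN_2$. Then $hu_t\in h_i\NN$ for all $i\in\alpha$, so $hu_t(T_2)\subset W_\alpha$. Lemma 3.1 gives an isotopy, compactly supported in $W_\alpha$, which carries $h|_{T_2}$ to $h'|_{T_2}$. It follows that
\[ \mathbf E_\beta\subset\mathbf E_\alpha\quad\text{whenever }\alpha\text{ is a face of }\beta. \]

We now define a simplicial map on the barycentric subdivision of $K$, sending each simplex $\alpha_0<\dots<\alpha_j$ into $\mathbf E_{\alpha_0}$. We use induction on $j$. The boundary of this simplex has already been sent into $\mathbf E_{\alpha_0}$, and the map extends because $\mathbf E_{\alpha_0}$ is a contractible Kan complex. Let $e:K\to\mathcal C(T_2,M)$ be the adjoint map. It satisfies (i).

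Given $h$, the point $\kappa(h)$ lies in a simplex $\alpha_0<\dots<\alpha_j$ with $h\in\UU_{\alpha_j}\subset\UU_{\alpha_0}$. Hence $e(\kappa(h))=\gamma h|_{T_2}$ for some $\gamma\in\Gamma(W_{\alpha_0})$. By (3), the element $g=h^{-1}\gamma h$ lies in $\Gamma(O_4)\subset\Gamma(T_4)$. This proves (ii).
\end{proof}

We can now finish the proof of Proposition 4.2. Consider
\[ \{(h,g)\in\Gamma\times\Gamma(T_4):hg=e(\kappa(h))\text{ on }T_1\}\longrightarrow\Gamma. \tag{4} \]
Given $h_0$, take $g_0$ as in Lemma 4.2(ii). For $h$ near $h_0$ put $u=g_0^{-1}h^{-1}e(\kappa(h))$, extended by the identity on $X$. By Lemma 4.2(i), $u$ is an open embedding on $O_2$, and it is the inclusion when $h=h_0$. Proposition 3.1(i), with $C=T_1$, gives the local section $g=g_0\widehat u$. Hence (4) is a principal bundle with group
\[ \HH_\partial(S\times[-4,-1])\times\HH_\partial(S\times[1,4]). \]
This group is contractible. For $k=2$ this is the Alexander trick. For $k=1$ each factor is the group $\HH_\partial$ of a solid torus. It is isomorphic to $\Omega$, so it has CW type. It is weakly contractible by Proposition 3.2, since the boundary of a solid torus carries its fundamental group. Therefore (4) has a global section $h\mapsto g_1(h)$.

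Next put $\Gamma''=\HH_{X\cup T_1}(M)$. We have $\Gamma''=\Gamma'$ for $k=2$, and $\Gamma''=\Gamma'\times\Gamma(V_{1/4})$ for $k=1$. In both cases $\Gamma''$ has CW type. The projection
\[ Z=\{(p,f)\in K\times\Gamma:f=e(p)\text{ on }T_1\}\longrightarrow K \]
has local sections by Lemma 4.2(i) and Proposition 3.1(i), so it is a principal $\Gamma''$-bundle. By Lemma 2.2(i), $Z$ has CW type. The map $h\mapsto hg_1(h)$ factors through $Z$, by way of $\zeta(h)=(\kappa(h),hg_1(h))$. It is homotopic to $id_\Gamma$ because $\Gamma(V_8)$ is contractible. Hence $\Gamma$ has CW type.

Finally, apply to $\zeta(h)$ the admissible fiber preserving map of Lemma 2.2(i), and let $a(h)$ be the $\Gamma$-coordinate of the result. Then $a$ is admissible, and $a(h)^{-1}hg_1(h)\in\Gamma''$. Write this element as $r(h)g_2(h)$, where $r(h)\in\Gamma'$, with $g_2(h)=id$ for $k=2$ and $g_2(h)\in\Gamma(V_{1/4})$ for $k=1$. Put $g(h)=g_2(h)g_1(h)^{-1}$. This completes the induction and the proof of Proposition 4.2. \qed

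\subsection{Proof of Proposition 4.1}\mbox{}

We remain for the moment in the setting of \S4.1. Fix a metric $d$ on $M$, and give $\HH_X(M)$ the left invariant metric $\rho(f,h)=\sup_pd(f^{-1}(p),h^{-1}(p))$. Take a decomposition $X_0\subset\dots\subset X_m$ whose charts have diameter less than $\varepsilon$, with charts of equal index disjoint. Starting from the trivial group $\HH_{X_m}(M)$, Proposition 4.2 shows that every $\HH_{X_j}(M)$ has CW type. Applying its factorization $m$ times gives
\[ h=a_1(h)\cdots a_m(h)\cdot g_m(h)\cdots g_1(h), \]
where each $a_j$ is admissible and $g_j(h)$ is supported in the $j$-th chart. The product of the $g_j(h)$ of any one index moves points by less than $\varepsilon$, and there are four indices. So the admissible map $a_1\cdots a_m$ is $4\varepsilon$-close to the identity map of $\HH_X(M)$. By Proposition 3.1(ii) and Lemma 2.1, $\HH_X(M)$ is an ANR.

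Now let $M$ be compact, possibly with boundary. Attaching an open exterior collar to both $M$ and $X$, we conclude from the above that $\HH_{X\cup\partial M}(M)$ is an ANR. This group is the kernel of the restriction
\[ \HH_X(M)\to\HH_{X\cap\partial M}(\partial M), \]
whose target is an ANR by \cite{LM} and \cite[Lemma 3.2]{Ya1}. It remains to find a local section at $id$, for then $\HH_X(M)$ is locally a product of ANR's. Take a collar $\partial M\times I\subset M$ and a map $w:\partial M\to I$ with $w^{-1}(0)=X\cap\partial M$. Choose $w$ so small that $\{p\}\times[0,w(p)]$ misses $X$ whenever $w(p)>0$. For $f$ near $id$ in the target, choose paths $f_t$ from $f_0=f$ to $f_1=id$, depending continuously on $f$. Extend $f$ over $M$ by
\[ (p,\,t\,w(p))\mapsto(f_t(p),\,t\,w(f_t(p)))\qquad(t\in I), \]
and by the identity elsewhere. This is the required section. \qed

\section{Homotopy absorption property and noncompact 3-manifolds}

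\subsection{The compact case}\mbox{}

We use three known results.

(A) A homeomorphism of a compact PL 3-manifold which is the identity near a closed set is a uniform limit of PL homeomorphisms which are the identity near that set. This is the relative form of Moise's approximation theorem \cite{Mo, Hm}.

(B) The group of PL homeomorphisms of a compact polyhedron which fix a given subpolyhedron is locally contractible \cite{Ga}.

(C) A dense, uniformly locally contractible subset of a metric ANR has the h.n.\ complement \cite[\S2]{To}.

They are combined as in \cite{GH}.

\begin{proposition}
If $M$ is a compact PL 3-manifold and $X$ is a subpolyhedron, then $\HH^{\rm PL}_X(M)\cap\HH_X(M)_0$ has the h.n.\ complement in $\HH_X(M)_0$.
\end{proposition}

\begin{proof}
By (B) this subgroup is uniformly locally contractible for a left invariant metric. By (A), (C) and Proposition 4.1, it suffices to approximate each $h\in\HH_X(M)_0$ by homeomorphisms which are the identity near $X$.

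Take a path $\phi_t$ from $id$ to $h$ in $\HH_X(M)$, and a triangulation of $X$ of mesh less than $\varepsilon$. Suppose inductively that every $\phi_t$ is the identity on a closed polyhedral neighborhood $N$ of the $(k-1)$-skeleton of $X$. The parts of the $k$-simplices outside $\Int N$ are disjoint compact sets. Surround them by disjoint open sets of diameter less than $\varepsilon$, with union $O$. A sufficiently small compact neighborhood $C$ of these parts satisfies $\phi_t(C)\subset O$ for all $t$.

Lemma 3.1, applied with $X\cup N$ in place of $X$, gives an isotopy $g_t$ supported in $O$ which agrees with $\phi_t$ on $C$. Then $g_t^{-1}\phi_t$ is $\varepsilon$-close to $\phi_t$, and it is the identity on the neighborhood $N\cup C$ of the $k$-skeleton. After four steps we have a $4\varepsilon$-approximation of $h$ of the required kind.
\end{proof}

\subsection{The noncompact case}\mbox{}

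\begin{proposition}
Suppose $M$ is a noncompact connected PL 3-manifold, $X$ is a compact subpolyhedron, and $G=\HH_X(M)_0$ is locally contractible. Then $G$ is an ANR, and $\HH^{\rm PL,c}_X(M)\cap G$ has the h.n.\ complement in $G$.
\end{proposition}

\begin{proof}
Exhaust $M$ by compact PL 3-submanifolds $M_j$ with $X\subset M_1$ and $M_j\subset\Int_MM_{j+1}$. The groups
\[ F_j=\HH_{X\cup\cl(M\setminus M_j)}(M)_0\cong\HH_{X\cup\Fr M_j}(M_j)_0 \]
form an increasing sequence of closed subgroups of $G$. By Propositions 4.1 and 5.1, each $F_j$ is an ANR and has a homotopy $\alpha^j_t$ which absorbs it into its PL elements. Fix a left invariant metric $\rho$ on $G$.

Since $G$ is connected and locally contractible, every point of $G$ has an open neighborhood $\UU$ on which we can choose paths from $id$ to $h$, depending continuously on $h$. Apply Lemma 3.1 with $Y=\UU\times[1,\infty)$, $C_{(h,\lambda)}=M_{\lfloor\lambda\rfloor}$ and $O=M$. We obtain a map $c:Y\to G$ which locally takes its values in some $F_j$, and which satisfies $c(h,\lambda)=h$ on $M_{\lfloor\lambda\rfloor}$. By left invariance,
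\[ \sup_{h\in\UU}\rho(c(h,\lambda),h)\to0\qquad(\lambda\to\infty). \tag{5} \]

(1) The telescope $\bigcup_jF_j\times[j,j+1]\subset G\times[1,\infty)$ is an ANR, by the sum theorem and the local character of ANR's. Choose a map $\nu:Y\to[1,\infty)$ so large that $c(y)\in F_j$ whenever $j\geq\nu(y)-1$. Then $(c,\nu)$ maps $Y$ into the telescope, so $c$ is admissible. Take $\UU$ to be a neighborhood of $id$. By (5) and Lemma 2.1, $G$ is an ANR.

(2) Following the idea of \cite[\S3]{Ya3}, we now combine the homotopies $\alpha^j$. Take a locally finite open cover $\{Y_j\}_{j\geq1}$ of $Y$ with $c(\cl Y_j)\subset F_j$. Put $c_0=c$, and define
\[ c_j(y)=\alpha^j_{\beta_j(y)}(c_{j-1}(y))\quad(y\in\cl Y_j),\qquad c_j(y)=c_{j-1}(y)\quad(y\notin Y_j). \]
Here $\beta_j:Y\to I$ is positive exactly on $Y_j$, and is so small that $c_j$ and $c_{j-1}$ differ by at most $2^{-j}/\lambda$ at $(h,\lambda)$. The definition makes sense because $c_{j-1}(\cl Y_j)\subset F_j$: each earlier step either left a value unchanged or placed it in some $F_i\subset F_j$.

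The sequence $c_j$ is locally eventually constant. Its limit $c'$ takes values in $\HH^{\rm PL,c}_X(M)\cap G$ and satisfies (5). Setting $c'(h,\infty)=h$ gives an absorbing homotopy on $\UU$. As recalled in \S2.1, such local homotopies suffice.
\end{proof}

\subsection{Proof of Theorem 1.3}\mbox{}

(i) Enlarge $N$ along the collar so that $X\subset N$. The group $\HH_N(M)$ is contractible: conjugate by translations of $\Fr N\times[0,\infty)$ and let the translation length tend to infinity. Apply Proposition 3.1(i) with $C=N$ and $U=M$. For $h$ near $id$ it gives $h=\widehat h\cdot(\widehat h^{-1}h)$. The second factor lies in $\HH_N(M)$. The first lies near $id$ in a group with a fixed compact support, and such a group is locally contractible by Proposition 3.1(ii). Hence a neighborhood of $id$ contracts in $\HH_X(M)$, and condition (a) holds.

(ii) Elements of $\HH(M)_0$ fix all ends of $M$. They therefore extend, in a continuous manner, to homeomorphisms of $\R^3$ which fix the deleted points. Choose round balls $B_i$ tending to infinity, each with exactly two deleted points $p_i,q_i$ in its interior and none on its boundary.

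Evaluation at $(p_i,q_i)$ maps $\HH(\R^3)$ by a fibration onto the configuration space of ordered pairs in $\R^3$, which is homotopy equivalent to $\mathbb S^2$. Since $\pi_2(\HH(\R^3))=\pi_2(O(3))=0$, the connecting homomorphism sends a generator of $\pi_2(\mathbb S^2)$ to a nontrivial element of $\pi_1(\HH_{\{p_i,q_i\}}(\R^3))$. The generator comes from configurations in $\Int B_i$. Comparing with the evaluation fibration of $\HH_\partial(B_i)$, we see that this element is represented by a loop of homeomorphisms supported in $B_i$.

These loops lie in $\HH(M)_0$, are essential there, and converge to the identity as $i\to\infty$. So $\HH(M)_0$ is not locally contractible. \qed

\section{Some problems}

\begin{problem}
Is $\HH_\partial(B^n)$ an ANR for $n\geq4$?
\end{problem}

The arguments of \S\S4.2 and 4.3 do not use any three-dimensional topology, but those of \S4.4 depend on Proposition 3.2. That proposition has no analogue in higher dimensions: Budney and Gabai \cite{BG} show that $\pi_{n-4}(\HH_\partial(\mathbb S^1\times B^{n-1}))$ is not finitely generated for $n\geq4$. A substitute for Lemma 4.1 would therefore require a new idea.

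\begin{problem}
Describe in terms of the ends of a noncompact 3-manifold $M$ when $\HH(M)_0$ is locally contractible. What happens for the Whitehead manifold?
\end{problem}

\end{document}
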